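\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sT}{\mathscr T}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
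\newcommand{\st}{\mathsf t}
\newcommand{\sr}{\mathsf r}
\newcommand{\eps}{\varepsilon}
\newcommand{\Os}{O^\sharp}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\db}[1]{[\![#1]\!]}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Quasilinear singular SPDEs with arbitrarily degenerate diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global renormalised solutions of
$\partial_tv=\Delta A(v)+\sigma(v)\xi$ for an arbitrary nondecreasing Lipschitz
function $A$. Smoothness and ellipticity of $A$ are required only where the
noise acts, and $\sigma$ has to vanish fast enough at the boundary of that set.
The result holds in every dimension, on the torus and on the whole space, for
bounded measurable initial data, and for subcritical Gaussian noises down to the
threshold of variance blow-up. The counterterms are local. It covers multi-phase
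Stefan problems driven by space-time white noise on the line, and it contains
the theorem of Gerencs\'er and Hairer on the quasilinear generalised KPZ
equation. The main tool is an approximate Kato inequality for the renormalised
equation.
\end{abstract}

\tableofcontents

\section{Introduction}

The first solution theories for quasilinear singular SPDEs \cite{OW,FG,BDH}
treated noises only slightly too rough for classical methods. Gerencs\'er and
Hairer \cite{GH} then brought such equations within reach of regularity
structures \cite{Ha}. Their main theorem concerns
\begin{equation}\label{eq:u}
(\partial_t-a(u)\Delta)u=F_0(u)|\nabla u|^2+F_1(u)\xi
\end{equation}
on the circle. If $a$ is bounded away from zero, the initial condition is
H\"older continuous and $\xi$ is a little smoother than space-time white noise,
then approximations with a local counterterm converge up to a random time. The
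restriction on the noise has since been removed. White noise was reached in
\cite{Ge,BGN}, with global existence in \cite{BGN}, and the full subcritical
regime in \cite{BD}; see also \cite{BHK} and, for additive noise,
\cite{OSSW,LOTT}. For constant $a$, Sauer and Steele \cite{SS} control the
initial layer for bounded data and deduce pathwise global existence. All these
works rely on uniform ellipticity.

The results we know of without ellipticity concern the porous medium operator.
Using It\^o calculus, Dareiotis, Gerencs\'er and Gess \cite{DGG} construct
martingale solutions for space-time white noise, and strong solutions for a
class of small noise coefficients that vanish at the degeneracy. Tempelmayr and
Weber \cite{TW} prove a priori bounds in the first singular regime, again for a
noise coefficient that vanishes there fast enough.

In this article we prove convergence of the renormalised approximations with no
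assumption on the form of the degeneracy. A change of unknown, in the spirit of
\cite{BGN}, turns \eqref{eq:u} into
\begin{equation}\label{eq:v}
\partial_tv=\Delta A(v)+\sigma(v)\xi ,\qquad A'=a .
\end{equation}
We allow any nondecreasing Lipschitz $A$. Thus $a$ may jump, vanish on
infinitely many intervals, or be merely measurable outside the set where the
noise acts. Solutions are in general discontinuous, and we do not obtain them
from a fixed point problem. Instead we show that Kato's inequality, which gives
the $L^1$ contraction for the deterministic equation, survives renormalisation
up to a small error. Since this estimate is local, it also removes the
compactness of the domain and the continuity of the initial condition.

The price is a vanishing condition on $\sigma$. In one dimension it is
polynomial if the degeneracy is, with an order that we have not optimised. In
higher dimensions the rate comes from a deterministic continuity theorem and is
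not explicit. Noise that acts on the degenerate set itself is not covered.

We now give precise statements. Write $z=(t,x)\in\R^{1+d}$ and
$|z|=|t|^{1/2}\vee|x|$, and use the same norm for frequencies. Let $\Lambda$ be
the product of $\R$ or $\{0\}$ with $\R^d$ or $(2\pi\mathbf Z)^d$, equipped with
its Haar measure. These choices allow for noises that are constant in time or
periodic in space. Set $D=d+2$ if the first factor is $\R$, and $D=d$ otherwise.

\begin{assumption}\label{as:noise}
The noise $\xi$ is centred, stationary and Gaussian, with covariance
$\int_\Lambda e^{i\omega\cdot z}S(\omega)\,d\omega$. There are
$\alpha_0\in(0,1)$ and $s\in[1,\infty]$ such that $\theta=D(1-1/s)$ satisfies
$\theta\ge2$ and $\theta>4-4\alpha_0$, and
\[
\|S\|_{L^s(|\omega|\le r)}\lesssim r^{4-2\alpha_0-\theta},\qquad r\ge1 .
\]
\end{assumption}

If $D\ge2$ and $S\lesssim(1+|\omega|)^{4-2\bar\alpha-D}$ with
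$0\vee(1-D/4)<\bar\alpha\le1$, this holds for $\alpha_0$ slightly below
$\bar\alpha$. Such a noise has regularity just below $\bar\alpha-2$, and the
lower bound is subcriticality together with the absence of variance blow-up
(see \cite{Ha2}). Space-time white noise for $d=1$ and spatial white noise for
$d=2,3$ are included. So are the noises of \cite{GH}, whose covariance is bounded
by $|z|^{-3+\nu}$ with $\nu$ in the singular range $(0,1)$: the Hausdorff--Young
inequality gives the assumption with some $\alpha_0>1/2$.

Let $\xi^\eps=\rho^\eps*\xi$, where $\rho^\eps$ is the parabolic rescaling of a
smooth compactly supported function $\rho$ of integral one. Consider
\begin{equation}\label{eq:ren}
\partial_tv^\eps=\Delta A(v^\eps)+\sigma(v^\eps)\xi^\eps-h^\eps(v^\eps)
-\nabla\cdot H^\eps(v^\eps),\qquad v^\eps(0)=v_0,
\end{equation}
on $\R_+\times\R^d$. The torus corresponds to periodic noise and data. Put
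$\jb x=(1+|x|^2)^{1/2}$ and $\|w\|_*=\int|w|e^{-\jb x}dx$.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and let $\xi$ satisfy Assumption~\ref{as:noise}. Let $A$ be
nondecreasing and Lipschitz, and let $O\subset(-R,R)$ be an open set on which $A$
is smooth and $a=A'>0$. There are integers $J,N$, depending only on
$d,\alpha_0,\theta$, and a Lipschitz function $b\ge0$ with $\{b>0\}=O$, with the
following property. If $\sigma$ vanishes outside $O$, is smooth in $O$, and
\begin{equation}\label{eq:sigma}
|\sigma^{(j)}|\lesssim b^N\quad\text{on }O,\qquad 0\le j\le J,
\end{equation}
then there are deterministic Lipschitz functions $h^\eps$, $H^\eps$ such that:
\begin{enumerate}[(i)]
\item For every measurable $v_0$ with $|v_0|\le R$, equation \eqref{eq:ren} has a
unique bounded distributional solution. It is continuous in time for
$\|\cdot\|_*$.
\item There is a process $v=v^0$, independent of $\rho$, such that for every $T$
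\[
\sup_{|v_0|\le R}\ \sup_{t\le T}\|v^\eps(t)-v(t)\|_*\to0\quad\text{in probability
as }\eps\to0 .
\]
\item There is $\kappa>0$ such that, for $\upsilon\in(0,1)$ and
$\eps,\tilde\eps\in[0,1]$, solutions with data $v_0,\tilde v_0$ satisfy
\begin{equation}\label{eq:stab}
\sup_{t\le T}\|v^\eps(t)-\tilde v^{\tilde\eps}(t)\|_*\le
\mathfrak C\big(\|v_0-\tilde v_0\|_*+(\eps\vee\tilde\eps)^\kappa\big)^{1-\upsilon}.
\end{equation}
The random constant $\mathfrak C\ge1$ does not depend on the data, and all
moments of $\log\mathfrak C$ are bounded uniformly in $\eps,\tilde\eps$. For
spatially periodic noise one can take $\upsilon=0$.
\end{enumerate}
If $d=1$ and $1/a,a',\dots,a^{(J)}$ are bounded on $O$ by a power of $1/\fr$,
where $\fr=\operatorname{dist}(\cdot,\R\setminus O)$, then one can take for $b$ a
power of $\fr$.
\end{theorem}

Every $\sigma\in\cC_c^\infty(O)$ is admissible, in every dimension. For the
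two-phase Stefan problem on the line one has $A(v)=(v-1)_++v\wedge0$ and
$O=(-R,0)\cup(1,R)$, and \eqref{eq:sigma} asks $\sigma$ to vanish to a finite
order at $\partial O$. For equation \eqref{eq:u} we obtain the following
extension of \cite[Thm~1.1]{GH}.

\begin{theorem}\label{thm:kpz}
Let $\xi$ satisfy Assumption~\ref{as:noise} and be periodic in space, and let
$a>0$, $F_0$, $F_1$ be smooth. There are smooth deterministic functions
$C_0^\eps,C_1^\eps$ and, for every $R$, a random time $\tau>0$ with the following
property. For every measurable $u_0\colon\T^d\to[-R,R]$, the solutions of
\[
(\partial_t-a(u^\eps)\Delta)u^\eps=F_0(u^\eps)|\nabla u^\eps|^2
+F_1(u^\eps)\xi^\eps-C_0^\eps(u^\eps)-C_1^\eps(u^\eps)\cdot\nabla u^\eps
\]
exist on $[0,\tau]$ with probability tending to one. They converge in probability
in $\cC([0,\tau];L^1)\cap\cC^\alpha_{\rm loc}((0,\tau]\times\T^d)$, for all
$\alpha<\alpha_0$, to a limit independent of $\rho$. If $u_0$ is continuous, they
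also converge in $\cC([0,\tau]\times\T^d)$. If $F_1$ has compact support, they
converge in $\cC(\R_+;L^1_{\rm loc})$, and periodicity is not needed.
\end{theorem}

\begin{remark}
The counterterms $H^\eps$ and $C_1^\eps$ vanish if the law of $\xi^\eps$ is
invariant under $x\mapsto-x$. They also vanish if $\alpha_0>1/2$, and then
$C_0^\eps$ is a function of $a(u)$ times $(aF_1'F_1-a'F_1^2+F_1^2F_0)(u)$, as in
\cite{GH}. For general coefficients, $L^\infty$ cannot be replaced by any $L^p$
in Theorem~\ref{thm:kpz}. Indeed, for $d=1$, $a=F_0=1$ and $F_1=0$, the function
$e^u$ solves the heat equation, so the solutions with data $n\wedge\log(1/|x|)$
tend to infinity with $n$ at all positive times.
\end{remark}

The article is organised as follows. Section~\ref{sec:red} defines $b$ and
reduces the problem to estimates for smooth coefficients.
Section~\ref{sec:model} constructs the counterterms and a model. The model is a
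variant of that of \cite{OSSW,LOTT}, and we bound it by a Fourier space version
of Duch's flow equation for cumulants \cite{Du} (see also \cite{Po,CF}).
Section~\ref{sec:int} proves the approximate Kato inequality where the equation
is nondegenerate, and Section~\ref{sec:deg} extends it across the degenerate set.
The theorems are proved in Section~\ref{sec:proof}.

\section{Reduction to smooth coefficients}\label{sec:red}

Fix $\alpha<\alpha_1<\alpha_0$ so close to $\alpha_0$ that $\theta>4-4\alpha$ and
that $n\alpha'\notin\{1,2\}$ for all integers $n$ and all
$\alpha'\in[\alpha,\alpha_0)$. Put $\kappa=\alpha_0-\alpha_1$ and
$a_*=1\vee\sup a$, and normalise $A(0)=0$.

Let $B_r(z)$ be the closed parabolic ball, $B_r=B_r(0)$, and let
$[\cdot]_{\gamma;B}$ be the parabolic H\"older seminorm on $B$. Let $\sT_r(z)$
consist of the functions $\varphi((t-t_z)/r^2,(x-x_z)/r)$, where $\varphi$ is
smooth, supported in $B_1$, and $\|\varphi\|_{\cC^2}\le1$. The norm of $f$ in
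$\cC^{\alpha-2}$ is the supremum of $r^{-d-\alpha}|\jb{f,\varphi}|$ over
$\varphi\in\sT_r(z)$ and $r\le1$. We use the Schauder estimate from
$\cC^{\alpha-2}$ to $\cC^\alpha$ for the heat equation \cite{Ha}, and the
classical theory of uniformly parabolic quasilinear equations \cite{LSU}.

We also use \emph{Whitney partitions}. Let $\sr$ be continuous and positive on a
compact set $\Sigma$, with $\sr(y)\asymp\sr(z)$ whenever $|y-z|\le4\sr(z)$. Then
there are finitely many $z_j\in\Sigma$ and nonnegative
$\varphi_j\in C\sT_{\sr(z_j)}(z_j)$ such that $\sum\varphi_j\le1$, with equality
near $\Sigma$, and the balls $B_{2\sr(z_j)}(z_j)$ have bounded overlap.

\begin{definition}
A \emph{gauge} for $A$ is a $1$-Lipschitz function $b\colon\R\to[0,1]$, vanishing
outside $(-R,R)$, such that on $\{b>0\}$ the function $A$ is smooth, $a\ge b$,
and $|a^{(j)}|\le b^{-j}$ for $1\le j\le J$. We write $\Psi(p)=\int_0^pb$. If $a$
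is smooth and positive on $\R$, we say that $b$ satisfies (H) with constant $C_H$
if every classical solution of $\partial_t\bar v=\Delta A(\bar v)$ in the interior
of $B_1$ with $|\bar v|\le R$ satisfies
\begin{equation}\tag{H}
[\Psi(\bar v)]_{2/5;B_{1/2}}\le C_H .
\end{equation}
\end{definition}

For $\eta\in(0,1)$ choose smooth functions $A_\eta$ with $0<a_\eta\le a_*$, with
$a_\eta=a$ on $\{\fr\ge\eta/2\}$, and with $A_\eta\to A$ locally uniformly. If
$b$ is a gauge for $A$ with $\{b>0\}=O$, then $b\le\fr$, so
$b_\eta=(b-\eta)_+$ is a gauge for $A_\eta$.

\begin{lemma}\label{lem:gauge}
There is a gauge $b$ with $\{b>0\}=O$ such that $b_\eta$ satisfies \textup{(H)}
for $A_\eta$, uniformly in $\eta$. If $d=1$, every gauge with $\{b>0\}=O$ has
this property.
\end{lemma}

\begin{proof}
Let $U=A_\eta(\bar v)$. Suppose first that $d=1$. Testing the equation with $U$
times the square of a cutoff bounds $\partial_xU$ in $L^2(B_{7/8})$. The function
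$P=\partial_xU$ solves $\partial_tP=\partial_x(a_\eta(\bar v)\partial_xP)$, so the
local energy inequality bounds $\sup_t\int P^2dx$ on $B_{3/4}$. Both constants
depend only on $R$ and $a_*$. Hence $U$ is $1/2$-H\"older in $x$. If
$|U(t,x)-U(t',x)|=m$, then $\bar v(t)-\bar v(t')$ has one sign and modulus
$\gtrsim m$ on an interval of length $\asymp m^2$. Testing the equation with a
bump function on this interval gives $m\lesssim|t-t'|m^{-4}$. So $U$ is
$2/5$-H\"older in the parabolic metric, and (H) follows from $b_\eta\le a_\eta$.

For general $d$ we use the theorem of DiBenedetto and Vespri \cite{DV}. It states
that if $\beta$ is a maximal monotone graph with
$\beta(s_1)-\beta(s_2)\ge\gamma_0(s_1-s_2)$ for $s_1>s_2$, and
$|\beta|\le\gamma_1$ on $[-M,M]$, then weak solutions of
$\partial_t\beta(U)=\Delta U$ bounded by $M$ have an interior modulus of
continuity determined by $d,\gamma_0,\gamma_1,M$. We apply it with
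$\beta=A_\eta^{-1}$, after extending $A_\eta$ with slope $a_*$ outside $[-R,R]$.
It gives a modulus for $U$ on $B_{3/4}$ that is independent of $\eta$.

Let $z\in B_{1/2}$ and $p=\bar v(z)$, with $\fr(p)>\eta$. On the interval
$|p'-p|\le\fr(p)/2$, the coefficient $a_\eta=a$ is smooth and positive. Therefore
$\bar v$ stays in this interval on a ball around $z$ whose radius is bounded
below, locally uniformly in $p\in O$. Classical interior estimates give
$|\partial_t\bar v(z)|+|\nabla\bar v(z)|\le C(p)$, with $C$ locally bounded on $O$
and independent of $\eta$. Take for $b$ the largest $1$-Lipschitz function that
vanishes off $O$ and lies below $1$, $a$, $1/C$ and all $|a^{(j)}|^{-1/j}$, $j\le J$,
on $O$. It is positive on $O$. The first derivatives of
$\int_0^{\bar v}b_\eta$ are bounded by one on $B_{1/2}$, which gives (H).
\end{proof}

Fix such a gauge. Under the last assumption of Theorem~\ref{thm:main}, a small
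multiple of a power of $\fr$ will do. Let $\sigma_\eta=\chi_\eta\sigma$, where
$\chi_\eta$ is the indicator of $\{b\ge3\eta\}$ mollified at scale $\eta$. Then
$\sigma_\eta\in\cC^\infty_c(\{b_\eta>0\})$, $\sigma_\eta=\sigma$ on $\{b>4\eta\}$,
and $|\sigma_\eta^{(j)}|\lesssim b_\eta^{N-J}$ for $j\le J$, uniformly in $\eta$.
The next lemma deals with the limit $\eta\to0$ for fixed $\eps$.

\begin{lemma}\label{lem:fixed}
Let $h_\eta,H_\eta$ be smooth and converge uniformly to $h^\eps,H^\eps$. Suppose
that $h_\eta=0$ off $O$ and that $|h_\eta'|+|H_\eta'|\lesssim b$ uniformly in
$\eta$. Then Theorem~\ref{thm:main}(i) holds. The solution is the limit in
$\sup_{t\le T}\|\cdot\|_*$ of classical solutions, bounded by $R$, of the
equations with coefficients $(A_\eta,\sigma_\eta,h_\eta,H_\eta)$ and mollified
initial data.
\end{lemma}

\begin{proof}
Almost surely $|\xi^\eps|+|\nabla\xi^\eps|\lesssim\jb x^{1/4}$ on $[0,T]\times\R^d$.
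The constants $\pm R$ solve the approximating equations. Solving Dirichlet
problems on large balls and passing to the limit gives classical solutions
$v_\eta$ with $|v_\eta|\le R$. For $w=v_\eta(\cdot,\cdot+y)-v_\eta$ with $|y|\le1$
and any $L\ge1$, Kato's inequality gives
\[
\tfrac d{dt}\|w\|_*\lesssim L^{1/4}\|w\|_*+|y|+e^{-L/2}.
\]
So spatial translations are equicontinuous. The equation gives weak
equicontinuity in time. Hence $(v_\eta)$ is precompact for
$\sup_{t\le T}\|\cdot\|_*$, and every limit point solves \eqref{eq:ren}.

Uniqueness follows from an $H^{-1}$ estimate, a classical idea \cite{BC}. Given
two bounded solutions, put $w=e^{-\jb x}(v-\tilde v)$ and
$W=e^{-\jb x}(A(v)-A(\tilde v))$, so that $W^2\le a_*wW$. Since $b\le a$, the
increments of $\sigma,h^\eps,H^\eps$ are bounded by a multiple of those of $A$.
Thus $\partial_tw=(\Delta-1)W+E$ with
$\|E\|_{H^{-1}}\lesssim L^{1/4}\|W\|_{L^2}+e^{-L/2}$, and
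\[
\tfrac12\tfrac d{dt}\|w\|_{H^{-1}}^2=-\int wW+\jb{E,w}_{H^{-1}}
\le CL^{1/2}\|w\|^2_{H^{-1}}+Ce^{-L}.
\]
Apply Gronwall's lemma and let $L\to\infty$.
\end{proof}

In Sections~\ref{sec:model}--\ref{sec:deg} we drop the index $\eta$. That is, $a$
is smooth with $0<a\le a_*$, the gauge $b$ satisfies (H), and
$\sigma\in\cC_c^\infty(\{b>0\})$ satisfies $|\sigma^{(j)}|\le C_\sigma b^{N-J}$ for
$j\le J$. Constants depend on the coefficients only through $a_*,R,C_H,C_\sigma$.

\section{Counterterms and models}\label{sec:model}

\subsection{Formal solutions}

Give a variable $\lambda$ the degree $\alpha$, and variables $q_1,\dots,q_d$ the
degree $1$. Let $\cA$ be the algebra of polynomials in $(\lambda,q)$ modulo
monomials of degree at least $2$. Let $\cA_1$ be the ideal spanned by the
monomials of degree at least $1$. For $\beta=(n,l)$ we write
$|\beta|=n\alpha+|l|$, and $X_\beta$ for the coefficient of $\lambda^nq^l$ in
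$X$. Set
\[
\cB=\{\beta:\ n\ge1,\ |\beta|<2\}.
\]
On $\cB$ one has $|l|\le1$ and $|\beta|\ne1$. We also use power series in a
further variable $\iota$ of degree zero. In either algebra, $\fm$ denotes the
maximal ideal, and smooth functions act on $p+\fm$ by Taylor expansion. All
functions of $z$ in this section are smooth with derivatives of polynomial
growth.

Given smooth functions $h_\beta$, put
\[
f(V)=\lambda\sigma(V)\xi^\eps-\sum_{\beta\in\cB}\lambda^nh_\beta(V)(\nabla V)^l .
\]
Fix $p$ with $b(p)>0$. Let $c=a(p)$, let $g(V)=A(V)-A(p)-c(V-p)$, and let $G$ be
the Green's function of $\partial_t+1-c\Delta$. If $\phi$ is an affine function of
$x$ with values in $p+\fm$, the equation
\begin{equation}\label{eq:formal}
\partial_tV-\Delta A(V)+V-\phi=f(V)
\end{equation}
is equivalent to $V=\phi+G*(f(V)+\Delta g(V))$. Since $f$ carries a factor
$\lambda$ and $g$ vanishes to second order at $p$, this determines a unique
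solution $V[\phi]$ with values in $p+\fm$, order by order in $\fm$. Equation
\eqref{eq:formal} does not involve $c$. By uniqueness, Taylor expansion in $p$
therefore amounts to replacing $p$ by $p+\iota$. For the same reason, the
construction commutes with substituting an element of $\fm$ for $\iota$ and
elements of $\cA_1$ for the $q_i$.

We define the counterterms by requiring that, for all $p$,
\begin{equation}\label{eq:bphz}
\E f\big(V[p+q\cdot x]\big)(0)=0\quad\text{in }\cA .
\end{equation}
The coefficient $(n,l)$ of the left-hand side equals $-h_{(n,l)}(p)$ plus terms
involving only those $h_{(n',l')}$ with $n'<n$. So \eqref{eq:bphz} has a unique
solution. By induction, $h_\beta$ is a polynomial in $a',a'',\dots$ and
$\sigma,\sigma',\dots$, homogeneous of degree $n$ in the latter variables. Its
coefficients are smooth functions of $a\in[0,a_*]$, because
$G*F=\int_0^\infty e^{-t}e^{ct\Delta}F(\cdot-t)\,dt$. In particular $h_\beta$ is
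local, it vanishes off $\supp\sigma$, and for $J,N$ large
\begin{equation}\label{eq:hbound}
|h_\beta|+|h_\beta'|\le C_\eps b .
\end{equation}
The symmetry $\xi\mapsto-\xi$ shows that $h_\beta=0$ for odd $n$. Reflection
symmetry, if present, gives $h_\beta=0$ for $l\ne0$. We set
\[
h^\eps=\sum_nh_{(n,0)},\qquad H^\eps_i(p)=\sum_n\int_0^ph_{(n,e_i)} .
\]
The same local formulae define the counterterms on $O$ for the original
coefficients, with $h_\beta=0$ off $O$. For $\alpha_0>1/2$ only one term remains:
\begin{equation}\label{eq:h2}
h^\eps(p)=(\sigma\sigma')(p)\int G(z)\,\E\big[\xi^\eps(z)\xi^\eps(0)\big]\,dz .
\end{equation}

\subsection{The effective force}

We consider two regularisations $\xi^\eps$, $\tilde\xi^{\tilde\eps}$, possibly
with different mollifiers. Objects built from the second one carry a tilde, and
$\fd=(\eps\vee\tilde\eps)^\kappa$. In this subsection and in
Lemma~\ref{lem:centred} we assume that $|\sigma^{(j)}(p)|\le1$ for $j\le J$, and
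we allow constants to grow like a fixed power of $1/b(p)$. They do not depend on
$\eps,\tilde\eps$.

Let $\chi$ be smooth and even, equal to $1$ on $\{|k|\le1\}$ and to $0$ on
$\{|k|\ge2\}$. Let $\chi_\mu$ be its parabolic rescaling to $|k|\asymp1/\mu$, and
let $P_\mu$ be the corresponding Fourier multiplier. For $\mu\in(0,1]$ set
$\hat G_\mu=(1-\vartheta(\mu)\chi_\mu)\hat G$, where $\vartheta$ is smooth,
$\vartheta=1$ on $[0,1/2]$ and $\vartheta(1)=0$. For an $\fm$-valued function
$\psi$, solve
\[
Y=\psi+G_\mu*(f+\Delta g)(p+Y),\qquad\text{and put}\quad
F^1_\mu[\psi]=f(p+Y),\quad F^0_\mu[\psi]=g(p+Y).
\]
Since $P_\mu$ preserves polynomials, $V=V[\phi]$ satisfies
\begin{equation}\label{eq:eff}
f(V)=F_1^1[\phi-p]=F^1_\mu[P_\mu V-p],\qquad\mu\le1/2 .
\end{equation}
Differentiating the equation for $Y$ gives the flow equation
\begin{equation}\label{eq:flow}
\partial_\mu F^i_\mu[\psi]=DF^i_\mu[\psi]\,
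\big(\partial_\mu G_\mu*(F^1_\mu[\psi]+\Delta F^0_\mu[\psi])\big).
\end{equation}

Expand $F^i_\mu[\psi]=\sum\lambda^nF_\mu^{(i,n,m)}[\psi,\dots,\psi]$ into symmetric
$m$-linear forms. The \emph{types} $\st=(i,n,m)$ that occur have $n\alpha<2$, and
either $i=1$, $n\ge1$, or $i=0$, $n+m\ge2$. For $k=(k_1,\dots,k_m)$ define the
stationary random field
\[
X^\st_\mu(k;z)=e^{-iz\cdot\sum k_j}F^\st_\mu[e^{ik_1\cdot},\dots,e^{ik_m\cdot}](z).
\]
Below, $X^\st$ stands for any one of $X^\st$, $\tilde X^\st$ and
$\fd^{-1}(X^\st-\tilde X^\st)$. The flow of the last one is again bilinear in
these three families, so no distinction is needed.

For a list $\mathbf t=(\st_1,\dots,\st_r)$, write the joint cumulant of the
$X_\mu^{\st_j}(k^j;z_j)$ as
$\int e^{i\sum\omega_j\cdot z_j}E^{\mathbf t}_\mu(k;\omega)\,d\omega$. The integral
is over $\omega\in\Lambda^r$ with $\sum\omega_j=0$, and for $r=1$ it is absent. By
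Wick's theorem, $E^{\mathbf t}_\mu$ is a finite sum over connected pairings. Each
term is an integral, over the frequencies of the pairs outside a spanning tree,
of rapidly decaying spectral densities times a symbol that is smooth in $(\mu,k)$
and of polynomial growth. This justifies the differentiations below. It also
shows that $E_\mu$ and its $k$-derivatives converge for almost every $\omega$, as
$\mu\to0$, to the corresponding quantities $E_0$ for $f$ and $g$. Define
\[
\|E\|_{\mu,K}=\Big\|\sup_{|k_j|\le K/\mu}|E(k;\omega)|\Big\|_{L^s(|\omega_j|\le K/\mu)},
\qquad e(\mathbf t)=\sum_{j=1}^r(n_j\alpha_1-2i_j)+(r-1)\theta ,
\]
where the supremum is over all external frequencies.

\begin{lemma}\label{lem:cum}
For every list $\mathbf t$, every $K$, and every multiindex $w$ of parabolic degree
$|w|$, one has $\|\partial_k^wE_\mu^{\mathbf t}\|_{\mu,K}\lesssim\mu^{e(\mathbf t)+|w|}$,
provided $J$ is large enough in terms of $\mathbf t$.
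\end{lemma}

\begin{proof}
By \eqref{eq:flow}, $\partial_\mu F^\st$ is a combination of terms in which
$\partial_\mu G_\mu*\Delta^{1-i''}F^{\st''}$ is inserted into an argument of
$F^{\st'}$, where $i'=i$, $n'+n''=n$ and $m'+m''=m+1$. Give a type the order
$2n+m-1\ge1$, so that the orders of $\st'$ and $\st''$ add up to that of $\st$. We
use induction on the total order of the list and, for fixed order, downward
induction on $r$, which is at most the order.

The symbol $\hat H$ of $\partial_\mu G_\mu*\Delta^{1-i''}$ is supported in
$\{|k|\le2/\mu\}$, and $|\partial^w\hat H|\lesssim\mu^{2i''-1+|w|}$.
Differentiate, say, the first entry of the cumulant. The formula for cumulants of
a product gives terms of two kinds:
\begin{gather*}
\int_\Lambda\hat H(k_*)\,E^{(\st',\st'',\st_2,\dots,\st_r)}
\big((k',k_*),k'',\dots;\omega_1-\nu,\nu,\omega_2,\dots,\omega_r\big)\,d\nu,\\
\hat H(k_*)\,E^{(\st',\st_I)}\big((k',k_*),\dots;\omega_1-\nu,\omega_I\big)\,
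E^{(\st'',\st_{I^c})}\big(k'',\dots;\nu,\omega_{I^c}\big).
\end{gather*}
Here $k',k''$ partition $k^1$, $k_*=\nu+\sum k''_j$, $I\subset\{2,\dots,r\}$, and in
the second line $\nu=-\sum_{j\in I^c}\omega_j$. All frequencies are
$O(1/\mu)$. In the first line, H\"older's inequality in $\nu$ costs
$\mu^{-\theta}$, and the longer list has exponent $e(\mathbf t)-2i''+\theta$. In the
second line the $L^s$ norm factorises, and the two exponents add up to
$e(\mathbf t)-2i''$. With $e=e(\mathbf t)$, the induction hypothesis gives
\begin{equation}\label{eq:dE}
\|\partial_\mu\partial_k^wE^{\mathbf t}_\mu\|_{\mu,K}\lesssim\mu^{e+|w|-1}.
\end{equation}
If $e+|w|>0$ and $\partial_k^wE_0=0$, we integrate from $0$, using that
$\|\cdot\|_{\mu,K}\le\|\cdot\|_{\mu',K}$ for $\mu'\le\mu$. We now go through the
cases.

Let $r=1$. Then $E_0$ is a polynomial in $k$, and $\partial^wE_0=0$ whenever
$e+|w|>0$. For the remaining $w$, the mean value theorem and downward induction on
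$|w|$ reduce the claim to $k=0$. If $i=1$, then $e+|w|<0$. By \eqref{eq:bphz} with
$p+\iota$ in place of $p$, and by \eqref{eq:eff},
$\E F^1_1[\iota+q\cdot x](0)=0$. This says exactly that $\partial^wE_1(0)=0$ for
these $w$, so we integrate \eqref{eq:dE} from $1$. If $i=0$, only $n=0$, $w=0$
remains. For $\lambda=0$ and constant $\psi$ one has $Y=\psi$, so $E_\mu(0)$ does
not depend on $\mu$ and is bounded.

Let $r\ge2$. The cumulant vanishes if some $n_j$ is zero or if $\sum n_j$ is odd.
If $\sum n_j\ge4$, then $E_0=0$ and
\[
e\ge4\alpha_1-4+\theta+(r-2)(\theta-2)>0 .
\]
Otherwise $r=2$ and $n_1=n_2=1$. If one of the $i_j$ is zero, then $E_0=0$ and
$e\ge2\alpha_1-2+\theta>0$.

It remains to treat $i_1=i_2=1$. The part of $F^1_\mu$ linear in $\lambda$ is
$\sigma(p+Y^0)\xi^\eps$, where $Y^0=\psi+\Delta G_\mu*F^0_\mu[\psi]|_{\lambda=0}$.
By the bounds for the types $(0,0,m)$, which have lower order, $X^{\st_j}$ is the
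noise times a deterministic symbol whose $w$-th derivative is $O(\mu^{|w|})$ for
frequencies of size $O(1/\mu)$. The cross-spectral densities of $\xi^\eps$,
$\tilde\xi^{\tilde\eps}$ and $\fd^{-1}(\xi^\eps-\tilde\xi^{\tilde\eps})$ are
$O((1+|\omega|)^{2\kappa}S)$. Assumption~\ref{as:noise} therefore gives the bound
with $e=2\alpha_1-4+\theta$.
\end{proof}

\begin{lemma}\label{lem:path}
Let $\st=(1,n,m)$. There is a random variable $\cN_0$, with all moments bounded,
such that for dyadic $\mu\le1/2$, all $y$, and all $\psi_j=P_{\mu/2}\psi_j$,
\[
|P_\mu F^\st_\mu[\psi_1,\dots,\psi_m](y)|\le\cN_0\,(1+|y|)^{\alpha/2}\mu^{n\alpha-2}
\prod_j\sup_{y'}\frac{|\psi_j(y')|}{(1+|y'-y|/\mu)^2}.
\]
The same holds for $\tilde F$ and for $\fd^{-1}(F-\tilde F)$.
\end{lemma}

\begin{proof}
The left-hand side is the modulus of the integral of $\prod\psi_j(y-y_j)$ against
a constant multiple of
\[
\mathcal F(y;y_1,\dots,y_m)=\int\prod_j\chi_{\mu/2}(k_j)e^{ik_j\cdot y_j}\,
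\Big[\chi_\mu\Big(\sum k_j-i\partial\Big)X^\st_\mu(k;\cdot)\Big](y)\,dk .
\]
Use Lemma~\ref{lem:cum} with $r=1,2$, and H\"older's inequality in $\omega$. The
$w$-th $k$-derivative of the square bracket is then
$O(\mu^{n\alpha_1-2+|w|})$ in $L^2(\mathbf P)$. By Gaussian hypercontractivity the
same holds in every $L^P(\mathbf P)$. Integration by parts gives
\[
\|\mathcal F\|_{L^P(\mathbf P)}\lesssim\mu^{n\alpha_1-2}
\prod_j\mu^{-d-2}(1+|y_j|/\mu)^{-d-5},
\]
and each derivative in $y$ costs the corresponding power of $1/\mu$. Now integrate
against $\prod(1+|y_j|/\mu)^2$ and apply the Sobolev embedding in $y$ on balls of
radius $\mu$. Sum the $P$-th moments over these balls and over $\mu$. For large
$P$ the sum converges, thanks to the factors $\mu^{\alpha_1-\alpha}$ and
$(1+|y|)^{-\alpha/2}$.
\end{proof}

Only finitely many types and derivatives are used below, which fixes $J$. Since
higher moments come from hypercontractivity, the power of $1/b(p)$ does not depend
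on $P$.

\subsection{The centred model}

For a base point $z$, choose the coefficients of $\phi$ recursively so that
$\nabla\phi\in\cA_1^d$, $V[\phi](z)=p$, and the part of $\nabla V[\phi](z)$ in
$\cA_1^d$ equals $q$. There is exactly one such choice. Write
\begin{equation}\label{eq:Pi}
\Pi_z(p,q):=V[\phi]=p+q\cdot(x-x_z)+\sum_{\beta\in\cB}\lambda^nq^l\,\Pi_{z,\beta}(p),
\end{equation}
and set $\Pi_z^-=f(\Pi_z)$ and $\Pi^0_z=\Pi_z-\phi$. These two have coefficients
only in $\cB$. All coefficients are jointly smooth in $z$, $p$ and the running
variable, and the following properties hold.
\begin{enumerate}[(M1)]
\item $\Pi_{z,\beta}(p)(z)=0$, and $\nabla\Pi_{z,\beta}(p)(z)=0$ if $|\beta|>1$.
\item $\partial_t\Pi_z-\Delta A(\Pi_z)=\Pi_z^--\Pi_z^0$ in $\cA$.
\item Given $y,z,p$, put $P=\Pi_z(p,q)(y)$. There is $Q\in\cA_1^d$ such that
$\Pi_z(p,q)=\Pi_y(P,Q)$ and $\Pi^-_z(p,q)=\Pi^-_y(P,Q)$.
\end{enumerate}
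Only (M3) needs an argument. By substitution, $\Pi_y(P,Q)$ is of the form
$V[\phi']$ with $\nabla\phi'\in\cA_1^d$. Its value at $y$ is $P$, and its gradient
there is $Q+\sum_{|\beta|<1}\lambda^n\nabla\Pi_{y,\beta}(P)(y)$. Choose $Q$ so that
the parts in $\cA_1^d$ of the two gradients agree at $y$. If the two solutions
agree to some order in $\fm$, their next coefficients differ by
$\phi_\beta-\phi'_\beta$. This affine function has zero value and zero gradient at
$y$, which proves (M3).

We call any smooth family with these properties a \emph{model}. Put
$J_0=\lceil2/\alpha\rceil+2$. The \emph{size} $\|\Pi\|_{z,p}$ is the least $\delta$
such that
\[
|\partial_p^j\Pi_{z,\beta}(y)|\le\delta r^{|\beta|},\qquad
|\jb{\partial_p^j\Pi^-_{z,\beta},\varphi}|\le\delta r^{d+|\beta|},\qquad
|\partial_p^j\Pi^0_{z,\beta}(y)|\le\delta
\]
for all $\beta\in\cB$, $j\le J_0$, $r\le2$, $y\in B_r(z)$ and $\varphi\in\sT_r(z)$.

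For a smooth real function $v$, define $q(z)\in\R^d$ by
\[
\nabla v(z)=q(z)+\sum_{|\beta|<1}\nabla\Pi_{z,\beta}(v(z))(z).
\]
Let $\ev_z\colon\cA\to\R$ be the linear map with $\ev_z(\lambda^nq^l)=q(z)^l$. We
call $v$ a \emph{solution} for the model if
\begin{equation}\label{eq:sol}
f(z):=(\partial_tv-\Delta A(v))(z)=\ev_z\Pi^-_z(v(z),q)(z).
\end{equation}
From Section~\ref{sec:int} on, $f$ denotes this real function. For the model
\eqref{eq:Pi}, equation \eqref{eq:sol} is exactly \eqref{eq:ren}. Indeed,
$\Pi_z(z)=p$ by (M1), and $\nabla\Pi_z(z)$ has degree at most $1$. As $h_{(n,e_i)}$
occurs only for $n\alpha<1$, no monomial is discarded in $f(\Pi_z)(z)$.

\begin{lemma}\label{lem:centred}
Let $z\in B_1$, and let $V$ be the expansion of $\Pi_z(p+\iota,q)$ up to order
$J_0+1$ in $\iota$. For every coefficient $V_\beta$ of degree $e>0$ and all dyadic
$\mu\le1/2$,
\begin{align}
|V_\beta(y)-V_\beta(y')|&\lesssim|y-y'|^{\alpha/2}(|y-z|+|y'-z|)^{e-\alpha/2},
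\label{eq:Vb}\\
|P_\mu f(V)_\beta(y)|&\lesssim\mu^{\alpha/2-2}(\mu+|y-z|)^{e-\alpha/2}.\label{eq:fb}
\end{align}
The constants are polynomial in the variables $\cN_0$. The same bounds hold for
$\fd^{-1}$ times the difference of the two models.
\end{lemma}

\begin{proof}
We use induction on the order in $\fm$. The part of $V$ without $\lambda$ is
$p+\iota+q\cdot(x-x_z)$. For lower order coefficients of degree $e'$,
\eqref{eq:Vb} and (M1) give $|P_\mu V_{\beta'}(y)|\lesssim(\mu+|y-z|)^{e'}$. Then
\eqref{eq:fb} follows from \eqref{eq:eff} and Lemma~\ref{lem:path}, because
$\mu(1+|y|)\lesssim\mu+|y-z|$. The function $g(V)_\beta$ is a sum of products of
lower order coefficients, so it satisfies \eqref{eq:Vb}. Hence
$\Delta g(V)_\beta$ satisfies \eqref{eq:fb}.

Decompose $G*(f(V)+\Delta g(V))_\beta=\sum_\mu U_\mu$ into Littlewood--Paley
blocks. Then
\[
|\partial^wU_\mu(y)|\lesssim\mu^{\alpha/2-|w|}(\mu+|y-z|)^{e-\alpha/2}.
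\]
The normalisation gives $V_\beta=\sum_\mu(U_\mu-T_zU_\mu)$, where $T_z$ is the
Taylor polynomial at $z$ of degree less than $e$. Put $r=|y-y'|$ and
$\varrho=|y-z|+|y'-z|$. For $\mu\le\varrho$, the increment of $U_\mu$ is
$O((1\wedge r/\mu)\mu^{\alpha/2}\varrho^{e-\alpha/2})$. That of $T_zU_\mu$ is
$O(r\mu^{e-1})$ if $e>1$, and zero otherwise. For $\mu>\varrho$, the increment of
$U_\mu-T_zU_\mu$ is $O(r\mu^{e-1})$ if $e<1$, and $O(r\varrho\mu^{e-2})$ if $e>1$.
Summation over $\mu$ gives \eqref{eq:Vb}. Every step is multilinear, so
telescoping gives the bounds on differences.
\end{proof}

\begin{proposition}\label{prop:model}
There are $N_0=N_0(d,\alpha)$ and a random variable $\cN\ge1$, with all moments
bounded uniformly in $\eps,\tilde\eps$, such that for all $z$, and all $p$ with
$b(p)>0$,
\[
\|\Pi\|_{z,p}+\|\tilde\Pi\|_{z,p}+\fd^{-1}\|\Pi-\tilde\Pi\|_{z,p}
\le\cN(1+|z|)^{\alpha/4}b(p)^{N_1},\qquad N_1=N-J-N_0 .
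\]
For spatially periodic noise, $|z|$ can be replaced by $|t|^{1/2}$.
\end{proposition}

\begin{proof}
Fix $p$ and let $z\in B_1$. The bound on $\Pi_{z,\beta}$ is \eqref{eq:Vb}, and that
on $\Pi^0_{z,\beta}=\sum U_\mu$ follows from the preceding proof. To bound
$\jb{\Pi^-_{z,\beta},\varphi}$ for $\varphi\in\sT_r(z)$, use \eqref{eq:fb} at a
scale $\mu\asymp r$ for the low frequencies. Each block with $\mu\ll r$ gains a
factor $(\mu/r)^2$ from $\varphi$, which makes the sum converge.

Apply these bounds to $\sigma/(C_\sigma b(p)^{N-J})$. The coefficient $(n,l)$ is
homogeneous of degree $n\ge1$ in $\sigma$, so for $\sigma$ itself we gain a factor
$b(p)^{N-J}$. We control one more $p$-derivative than is needed. The Sobolev
embedding on intervals of length $b(p)/2$ therefore bounds the supremum over $p$
by an integral over $\{b>0\}\subset(-R,R)$, at the cost of one power of $b$.
Finally, the construction commutes with translations. Summing high moments over
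unit balls gives the weight in $z$.
\end{proof}

\section{Interior estimates in the nondegenerate region}\label{sec:int}

For two solutions $v,\tilde v$, put $w=v-\tilde v$. For $t_1<t_2$ define
\[
\cK(\varphi)=\Big[\int|w|\varphi\,dx\Big]_{t_1}^{t_2}
-\int_{t_1}^{t_2}\!\!\int\big(|w|\partial_t\varphi+|A(v)-A(\tilde v)|\Delta\varphi\big).
\]
Kato's inequality states that $\cK(\varphi)\le0$ if $\varphi\ge0$ and
$f=\tilde f$ on $\supp\varphi$. All bounds below are uniform in $t_1,t_2$.

In this section we assume that $1/2\le a\le2$ and $|a^{(j)}|\le1$ on $[-2,2]$, for
$1\le j\le J$. Sizes of models are taken uniformly over $z\in B_1$ and $|p|\le2$.

\begin{proposition}\label{prop:int}
There are $\delta_0,c_0\in(0,1)$ with the following property. Let $\Pi,\tilde\Pi$
be models of size at most $\delta\le\delta_0$, with
$\|\Pi-\tilde\Pi\|\le\delta\fd$. Let $v,\tilde v$ be solutions on $B_1$ that are
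bounded by $\delta_0$. Then $[v]_{\alpha;B_{c_0}}\lesssim1$, and for
$\varphi\in\sT_{c_0}(0)$
\[
\Big|\int_{t_1}^{t_2}\!\!\int f\varphi\Big|\lesssim\delta,\qquad
\cK(\varphi)\lesssim\delta\big(\|w\|_{L^1(B_1)}+\fd\big)\quad\text{if }\varphi\ge0 .
\]
\end{proposition}

Fix $\gamma\in(2-\alpha,2)$. Put $\cR_z=v-\ev_z\Pi_z(v(z),q)$ and
$F_z=\ev_z\Pi_z^-(v(z),q)$. For a ball $B$ of radius $r$, let
\[
\db v_B=\sup_B|v|+r\sup_B|q|+r^\gamma\sup_{y,z\in B}\frac{|\cR_z(y)|}{|y-z|^\gamma}.
\]
Define $\db{v;\tilde v}_B$ in the same way from $(w,q-\tilde q,\cR-\tilde\cR)$.
Magnifying a ball of radius $r\le1$ to $B_1$ preserves these quantities, and
multiplies the size of a model by at most $r^\alpha$.

The next lemma is a gain of regularity. Its proof follows the scheme of
re-expansion, reconstruction and integration of \cite{OSSW}. We write
$X=\Os(m)$ if $|X|+|\tilde X|\lesssim m$ and $|X-\tilde X|\lesssim m\fD$, where
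$\fD=\db{v;\tilde v}_{B_1}+\fd$. Such bounds are stable under products and smooth
functions.

\begin{lemma}\label{lem:gain}
Let $\Pi,\tilde\Pi$ have size at most $\delta\le1$, let
$\|\Pi-\tilde\Pi\|\le\delta\fd$, and let $\db v_{B_1},\db{\tilde v}_{B_1}\le1$.
There are $\gamma'>\gamma$ and $r_1>0$ such that, for $z\in B_{1/2}$, $r\le r_1$
and $\varphi\in\sT_r(z)$,
\[
\cR_z=\Os(r^{\gamma'})\ \text{ on }B_r(z),\qquad
\jb{f,\varphi}=\delta\,\Os(r^{d+\alpha}).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: re-expansion.} Let $y,z\in B_{3/4}$ with $|y-z|\le r\le r_1$, and
write $\ev=\ev_z$. Say that $X\in\cA$ has \emph{scale} $r$ if
$X_\beta=\Os(r^{|\beta|})$ for all $\beta$. This class is stable under products and
under functions $\Gamma$ that are $\Os(1)$ in $\cC^{J_0}$. On it, $\ev$ commutes
with these operations up to errors $\Os(r^2)$. If $X$ has scale $r$ and $n\ge1$,
then
\[
\ev\big((r^\alpha\lambda)^nX\big)=r^{n\alpha}\ev X+\Os(r^{\gamma_1}).
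\]
Here $\gamma_1>2$, because no monomial containing $\lambda$ has degree exactly
$2$. We may assume $\gamma_1\le\gamma+\alpha$.

Take $P,Q$ from (M3) with $p=v(z)$. Then $P$ has scale $r$. For $y'\in B_r(y)$,
\begin{equation}\label{eq:reexp}
\Pi_z(p,q)(y')=P+Q\cdot(x_{y'}-x_y)+\sum_{\beta\in\cB}(r^\alpha\lambda)^n(rQ)^l\,
\Gamma_\beta(P),\qquad\Gamma_\beta=r^{-|\beta|}\Pi_{y,\beta}(\cdot)(y').
\end{equation}
Taking $y'=y+re_i$ and using induction on the power of $\lambda$ shows that $rQ$
has scale $r$. Put $\pi=v(y)-\ev P=\cR_z(y)=\Os(r^\gamma)$ and
$\varpi=q(y)-\ev Q$. Applying $\ev$ to \eqref{eq:reexp} gives
\begin{multline*}
(\cR_z-\cR_y)(y')=\pi+\varpi\cdot(x_{y'}-x_y)\\
+\sum_{\beta\in\cB}\big[q(y)^l\,\Pi_{y,\beta}(v(y))-(\ev Q)^l\,\Pi_{y,\beta}(\ev P)\big](y')
+\Os(r^{\gamma_1}).
\end{multline*}
The sum is $\Os(r^\alpha)\pi+\Os(r^{1+\alpha})\cdot\varpi$, and the left-hand side is
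$\Os(r^\gamma)$. Taking $y'=y+re_i$ again gives $\varpi=\Os(r^{\gamma-1})$, if $r_1$
is small. Thus
\begin{equation}\label{eq:three}
\cR_z-\cR_y=(\text{an affine function of }x)+\Os(r^{\gamma_1})\quad\text{on }B_r(y).
\end{equation}
The same computation for $\Pi^-$, with
$\Gamma_\beta=r^{-d-|\beta|}\jb{\Pi^-_{y,\beta}(\cdot),\varphi}$, gives
\begin{equation}\label{eq:coh}
\jb{F_z-F_y,\varphi}=\delta\,\Os(r^{d+\gamma_1}),\qquad\varphi\in\sT_r(y).
\end{equation}

\emph{Step 2: reconstruction.} As in \cite{MW}, take a nonnegative mollifier
$\psi$, even in $x$ and supported in $B_{1/2}$. With subscripts denoting mass
preserving rescaling, put $\phi_r=\psi_r*\psi_{r/2}*\psi_{r/4}*\cdots$. Let
$I_r(y)=(\phi_r*F_y)(y)$. By \eqref{eq:coh},
$I_r-\psi_r*I_{r/2}=\delta\Os(r^{\gamma_1-2})$. By \eqref{eq:sol}, $I_r\to f$
uniformly as $r\to0$. Summation gives
\begin{equation}\label{eq:rec}
\big(\phi_r*(f-F_y)\big)(y)=\delta\,\Os(r^{\gamma_1-2}),\qquad y\in B_{2/3}.
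\end{equation}
In particular $\phi_r*f=\delta\Os(r^{\alpha-2})$. Negative H\"older norms are
characterised by a single mollifier (see for instance \cite[Sec.~12]{CZ}), so the
second claim follows.

\emph{Step 3: integration.} Let $z\in B_{1/2}$ and $c=a(v(z))$. By (M2),
\[
(\partial_t-c\Delta)\cR_z=\Delta E+(f-F_z)+\ev\Pi_z^0,\qquad
E=A(v)-\ev A(\Pi_z)-c\cR_z .
\]
On $B_{2\varrho}(z)$ one has $\ev A(\Pi_z)=A(v-\cR_z)+\Os(\varrho^2)$ and
$v-v(z)=\Os(\varrho^\alpha)$. Since $\gamma+\alpha>2$, this gives
$E=\Os(\varrho^2)$. Let $r=\varrho^{1+\epsilon}$ with $\epsilon>0$ small. By
\eqref{eq:rec}, and by \eqref{eq:coh} at scale $\varrho$,
\[
(\partial_t-c\Delta)(\phi_r*\cR_z)=\Os(\varrho^{-C\epsilon})\quad\text{on }B_\varrho(z),
\]
with $C=C(d)$. Convolution with $\phi_r$ preserves affine functions of $x$. Hence
\eqref{eq:three} at scale $\varrho$ gives
$\cR_z-\phi_r*\cR_z=\Os(r^\gamma+\varrho^2)$ there.

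Fix $\epsilon$ so that $\gamma'':=\gamma(1+\epsilon)\wedge(2-C\epsilon)$ lies in
$(\gamma,2)$. By the maximum principle, $\cR_z$ is within $O(\varrho^{\gamma''})$ of
a solution $u_\varrho$ of $(\partial_t-c\Delta)u_\varrho=0$ on $B_\varrho(z)$. Apply
interior estimates to $u_\varrho-u_{\varrho/2}$. Summing over the larger scales
bounds $\partial_tu_\varrho$ and $\nabla^2u_\varrho$ by $O(\varrho^{\gamma''-2})$ on
$B_{\varrho/2}(z)$. Since $\cR_z=o(\varrho)$ on $B_\varrho(z)$, both $u_\varrho(z)$
and $\nabla u_\varrho(z)$ tend to zero with $\varrho$. Summing over the smaller
scales then gives
$|u_\varrho(z)|+\varrho|\nabla u_\varrho(z)|\lesssim\varrho^{\gamma''}$. Thus
$|\cR_z|\lesssim\varrho^{\gamma''}$ on $B_{\varrho/2}(z)$, and likewise for
$\tilde\cR_z$.

Now repeat the argument for $\cR_z-\tilde\cR_z$. All bounds gain a factor $\fD$.
There is one more source term, $(c-\tilde c)\Delta(\phi_r*\tilde\cR_z)$, which is
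$O(\fD\varrho^{\gamma''-2-2\epsilon})$ by what we have just proved. A smaller choice
of $\epsilon$ gives the first claim with some $\gamma'\in(\gamma,\gamma'')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:int}]
Under the assumptions of Lemma~\ref{lem:gain} we have, for every $\epsilon>0$,
\begin{equation}\label{eq:interp}
\db{v;\tilde v}_{B_{1/2}}\le\epsilon\,\db{v;\tilde v}_{B_1}
+C_\epsilon\big(\|w\|_{L^1(B_1)}+\fd\big).
\end{equation}
Indeed, $[w]_\alpha\lesssim\fD$ gives
$\sup_{B_{3/4}}|w|\lesssim r^\alpha\fD+r^{-d-2}\|w\|_{L^1}$. Evaluating
$\cR_z-\tilde\cR_z$ at $z+re_i$ gives
$|q-\tilde q|\lesssim r^{\gamma'-1}\fD+r^{-1}(\sup_{B_{3/4}}|w|+\fd)$. The quotient
$|\cR_z(y)-\tilde\cR_z(y)|/|y-z|^\gamma$ is $O(r^{\gamma'-\gamma}\fD)$ for
$|y-z|\le r$, and is otherwise $O(r^{-\gamma}(\sup|w|+\sup|q-\tilde q|+\fd))$.
Choosing these three radii in reverse order proves \eqref{eq:interp}.

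Let $\mathrm d_z$ be the distance from $z$ to the complement of $B_1$, and put
$m(\vartheta)=\sup_z\db v_{B_{\vartheta\mathrm d_z}(z)}$. By smoothness,
$m(\vartheta)\le1$ for small $\vartheta$. Suppose that $m(\vartheta)\le1$ for some
$\vartheta\le1/8$. Apply the rescaled \eqref{eq:interp} with $\tilde v=0$ and the
model with zero coefficients, taking $\delta=1$ and $\fd=\delta_0$. This gives
$m(\vartheta/2)\le\epsilon+C_\epsilon\delta_0$. For points at a distance comparable
to the radius of a ball, $\cR_z(y)$ is bounded directly in terms of $v$, $q$ and
the model. Hence $m(2\vartheta)\lesssim m(\vartheta/2)+\delta_0$. Choose $\epsilon$
and then $\delta_0$ small. By induction over dyadic $\vartheta$, $m(1/4)$ is as
small as we wish, and the same holds for $\tilde v$.

Now \eqref{eq:interp} applies on all these balls. Let
$\bar m=\sup_z\mathrm d_z^{d+2}\db{v;\tilde v}_{B_{\mathrm d_z/4}(z)}$, which is
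finite. The same covering argument gives
$\bar m\le C\epsilon\bar m+C_\epsilon(\|w\|_{L^1}+\fd)$, and we absorb the first
term. Let $\zeta$ be a cutoff supported in $B_{1/8}$ and equal to one on
$B_{1/16}$. Lemma~\ref{lem:gain}, applied on $B_{1/4}$, gives
\[
\|\zeta f\|_{\cC^{\alpha-2}}\lesssim\delta,\qquad
\|\zeta(f-\tilde f)\|_{\cC^{\alpha-2}}\lesssim\delta\big(\|w\|_{L^1(B_1)}+\fd\big).
\]
Moreover, $v$ and $\tilde v$ are small in $\cC^\alpha(B_{1/4})$. Take $c_0=1/32$.
Write $\zeta f=(\partial_t-\Delta)g$ with $\|g\|_\infty\lesssim\delta$ and integrate
by parts to bound $\int_{t_1}^{t_2}\!\int f\varphi$.

Finally, write $A(v)-A(\tilde v)=\mathsf aw$, so that
$\partial_tw=\Delta(\mathsf aw)+f-\tilde f$. The function $\zeta(\mathsf a-a(0))$ is
small in $\cC^\alpha$. By the Schauder estimate and a Neumann series, the equation
\[
(\partial_t-a(0)\Delta)w_1=\Delta\big(\zeta(\mathsf a-a(0))w_1\big)+\zeta(f-\tilde f)
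\]
has a solution on $[-1,1]\times\R^d$ with
$\|w_1\|_\infty\lesssim\delta(\|w\|_{L^1}+\fd)$. It is smooth, since the
coefficients are. On $B_{1/16}$, the function $w_2=w-w_1$ solves
$\partial_tw_2=\Delta(\mathsf aw_2)$. Hence
$\partial_t|w_2|\le\Delta(\mathsf a|w_2|)$. Since $||w|-|w_2||\le|w_1|$, we obtain
$\cK(\varphi)\lesssim\|w_1\|_\infty$.
\end{proof}

\section{Crossing the degenerate set}\label{sec:deg}

We return to the setting of Section~\ref{sec:model}. Let $v,\tilde v$ be classical
solutions of \eqref{eq:ren}, or of a parabolic rescaling of it, that are bounded
by $R$. We say that the models have \emph{strength} $\delta$ on a set if, for base
points in this set and all $p$ with $b(p)>0$,
\[
\|\Pi\|_{z,p},\ \|\tilde\Pi\|_{z,p}\le\delta\,b(p)^{N_1},\qquad
\|\Pi-\tilde\Pi\|_{z,p}\le\delta\fd\,b(p)^{N_1}.
\]
Magnification by $1/r$ multiplies the strength by $r^\alpha$. Throughout this
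section, the strength on the domain is $\delta\le\delta_1$, for a small constant
$\delta_1$. Call a ball \emph{$p$-good} for $v$ if $b(p)>0$ and
$|v-p|\le\delta_0b(p)^2/16$ on it.

\begin{lemma}\label{lem:good}
There is $N_2=N_2(d,\alpha)$ such that the following holds if $N_1\ge N_2$. Let
$r\le1$ and $\varphi\in\sT_r(z)$. If $B_{2r}(z)$ is $p$-good for $v$, then
$[v]_{\alpha;B_r(z)}\lesssim b(p)^{-N_2}r^{-\alpha}$ and
\begin{equation}\label{eq:good1}
\Big|\int_{t_1}^{t_2}\!\!\int f\varphi\Big|\lesssim\delta\,b(p)^{N_1-N_2}r^{d+\alpha}.
\end{equation}
If it is also $p$-good for $\tilde v$, and $\varphi\ge0$, then
\begin{equation}\label{eq:good2}
\cK(\varphi)\lesssim\delta\,b(p)^{N_1-N_2}r^{\alpha-2}\int_{B_{2r}(z)}(|w|+\fd).
\end{equation}
\end{lemma}

\begin{proof}
Put $c=a(p)\in[b(p),a_*]$, $\varsigma=b(p)^2/16$ and $r'=r/a_*$. For $y\in B_r(z)$
set
\[
\hat v(t,x)=\frac{v(y+(r'^2t,r'\sqrt c\,x))-p}{\varsigma},\qquad
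\hat A(\hat p)=\frac{A(p+\varsigma\hat p)-A(p)}{c\,\varsigma}.
\]
By the definition of a gauge, $\hat A$ satisfies the assumptions of
Section~\ref{sec:int}. Rescale $q$ by $r'\sqrt c/\varsigma$. The model then
transforms into a model for $\hat A$, for which $\hat v$ is a solution. Its size is
at most $C\delta r^\alpha b(p)^{N_1-C}$, and the same factor applies to the
difference of the two models. So Proposition~\ref{prop:int} applies if $\delta_1$
is small. It remains to write $\varphi$, by a partition of unity, as a sum of
$O(b(p)^{-C})$ test functions adapted to the resulting boxes.
\end{proof}

Put $\kappa_0=\alpha/10$ and $K=3/\kappa_0$. We now fix $N$ so large that
$N_1\ge N_2+4K+2$ and that \eqref{eq:hbound} holds. Since $\Psi'=b$ and $b$ is
$1$-Lipschitz, one has
\begin{equation}\label{eq:inv}
b(p)>0,\quad|\Psi(p')-\Psi(p)|\le\epsilon\,b(p)^3\quad\Longrightarrow\quad
|p'-p|\le2\epsilon\,b(p)^2
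\end{equation}
for $\epsilon<1/4$. A H\"older bound on $\Psi(v)$ thus provides good balls of
polynomial size.

\begin{lemma}\label{lem:force}
Suppose that $[\Psi(v)]_{\kappa_0;B_4}\le K_0$. For $z\in B_1$, $r\le1$ and
$\varphi\in\sT_r(z)$,
\[
\Big|\int_{t_1}^{t_2}\!\!\int f\varphi\Big|\lesssim_{K_0}
\delta\,r^{d+\alpha}\sup_{B_r(z)}b(v)^{2K+2}.
\]
\end{lemma}

\begin{proof}
Put $\sr(y)=\epsilon_0b(v(y))^K$, with $\epsilon_0$ small in terms of $K_0$. By
\eqref{eq:inv}, $B_{4\sr(y)}(y)$ is $v(y)$-good whenever $\sr(y)>0$. In
particular, $\sr$ is comparable to $\sr(y)$ on this ball. If $r\le\sr(y)$ for some
$y\in B_r(z)$, then \eqref{eq:good1} applies directly. Otherwise take a Whitney
partition of the compact set $B_r(z)\cap\{v\in\supp\sigma\}$. Outside this set,
$f\varphi=0$. The radii $r_j$ are smaller than $r$, so
$\varphi\varphi_j\in C\sT_{r_j}(z_j)$ and $\sum r_j^{d+2}\lesssim r^{d+2}$. By
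\eqref{eq:good1}, the integral is bounded by a multiple of
\[
\delta\sum_jr_j^{d+2}\,b(v(z_j))^{N_1-N_2-2K}
\lesssim\delta r^{d+2}\sup_{B_r(z)}b(v)^{2K+2}.\qedhere
\]
\end{proof}

The H\"older bound is inherited from (H). The point is that \eqref{eq:v} is stable
in the norm of $W^{-2,\infty}$, however degenerate $A$ is.

\begin{proposition}\label{prop:holder}
If $v$ is a solution on $B_8$ and $\delta_1$ is small, then
$[\Psi(v)]_{\kappa_0;B_4}\lesssim1$.
\end{proposition}

\begin{proof}
Write $U=\Psi(v)$, and let $\mathrm d_z$ be the distance to the complement of
$B_8$. By smoothness,
\[
L^{\kappa_0}:=\sup_{|y-z|\le\mathrm d_z/2}
\mathrm d_z^{\kappa_0}\frac{|U(y)-U(z)|}{|y-z|^{\kappa_0}}
\]
is finite. It suffices to bound $L$, so suppose that $L$ is large. Take a pair
$(y,z)$ attaining half of the supremum. Move $z$ to the origin and magnify so that
$\mathrm d_z$ becomes $L$. The strength is still at most $\delta$, and with
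$r=|y|$ we have
\begin{equation}\label{eq:contr}
[U]_{\kappa_0;B_{L/8}}\le2,\qquad|U(y)-U(0)|\ge r^{\kappa_0}/2 .
\end{equation}
In particular $r\le r_R:=(4R)^{1/\kappa_0}$. For a large constant $M$, put
$\varrho=Mr^{1-\alpha/4}$ and $\ell=r/M$. We take $M$ so large that
$r\le\varrho/4$, and we assume that $L$ is large compared with $M(1+r_R)$.

By Lemma~\ref{lem:force} and the Schauder estimate, there is a solution of
$(\partial_t-\Delta)g=f$ on $B_\varrho$, vanishing at $t=-\varrho^2$, with
$\|g\|_\infty\le C_M\delta\varrho^\alpha$. (Solve with $f$ cut off outside
$B_{2\varrho}$, and subtract the caloric extension of the value at time
$-\varrho^2$.) Let $\bar v$ solve $\partial_t\bar v=\Delta A(\bar v)$ in
$B_\varrho$, with $\bar v=v$ on the parabolic boundary. Set
\[
Z(t)=\int_{-\varrho^2}^t\big(A(v)-A(\bar v)-g\big)\,dt' .
\]
Then $\Delta Z=v-\bar v-g$. Writing $A(v)-A(\bar v)=\mathsf a(v-\bar v)$ with
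$0\le\mathsf a\le a_*$, we get
\[
\partial_tZ=\mathsf a\,\Delta Z+(\mathsf a-1)g .
\]
On the lateral boundary, $\partial_tZ=-g$. The maximum principle gives
$|Z|\lesssim\varrho^2\|g\|_\infty$, with a constant that does not depend on the
ellipticity. Consequently, averages of $v-\bar v$ against spatial mollifiers of
radius $\ell$ are $O(\|g\|_\infty\varrho^2\ell^{-2})$.

Let $\bar U=\Psi(\bar v)$. If $U-\bar U\ge m>0$ on a spatial ball, then
$v-\bar v\ge m$ there, because $\Psi$ is nondecreasing and $1$-Lipschitz. The same
holds with signs reversed. By \eqref{eq:contr} and (H), at the two points $0$ and
$y$ we therefore have
\begin{equation}\label{eq:close}
|U-\bar U|\lesssim\ell^{\kappa_0}+(\ell/\varrho)^{2/5}+\|g\|_\infty\varrho^2\ell^{-2}.
\end{equation}
By (H) we also have $|\bar U(y)-\bar U(0)|\lesssim(r/\varrho)^{2/5}=M^{-2/5}r^{\kappa_0}$.
Since $(2+\alpha)(1-\alpha/4)-2\ge\kappa_0$, we conclude that
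\[
|U(y)-U(0)|\le\big(CM^{-\kappa_0}+C_M\delta\big)r^{\kappa_0}.
\]
Choosing first $M$ and then $\delta_1$, we contradict \eqref{eq:contr}.
\end{proof}

We can now prove the approximate Kato inequality without any ellipticity.

\begin{proposition}\label{prop:kato}
If $v,\tilde v$ are solutions on $B_8$, then for all nonnegative
$\varphi\in\sT_1(0)$
\[
\cK(\varphi)\lesssim\delta\big(\|w\|_{L^1(B_8)}+\fd\big).
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:holder}, $\Psi(v)$ and $\Psi(\tilde v)$ are H\"older
continuous on $B_4$. Put $\mathsf b=b(v)\vee b(\tilde v)$ and
$\sr=\epsilon_0\mathsf b^K$. Let $y\in B_1$ with $\mathsf b(y)>0$, and suppose for
instance that $\mathsf b(y)=b(p)$ with $p=v(y)$. On $B_{4\sr(y)}(y)$, the
oscillations of $\Psi(v)$ and $\Psi(\tilde v)$ are at most $\epsilon\,b(p)^3$, where
$\epsilon$ is small with $\epsilon_0$. So $|v-p|\le\delta_0b(p)^2/64$ on this
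ball. Also $b(\tilde v)\le2b(p)$ there, since $\Psi$ changes by at least $b(p)^2$
while $b$ goes from $b(p)$ to $2b(p)$. Thus $\mathsf b\asymp\mathsf b(y)$ on the
ball.

Take a Whitney partition of the set of points of $B_1$ at which $v$ or $\tilde v$
lies in $\supp\sigma$. Both forces vanish on the support of
$\varphi(1-\sum\varphi_j)$, so this function contributes a nonpositive amount to
$\cK$. Consider one of the remaining pieces $\varphi\varphi_j$, with centre $y$,
radius $\sr=\sr(y)$, and $p$ as above. There are two cases.

Suppose that $|w|\le\delta_0b(p)^2/64$ at some point of $B_{2\sr}(y)$. By
\eqref{eq:inv}, applied at this point, the ball is $p$-good for both solutions.
Then \eqref{eq:good2} and $N_1-N_2\ge2K$ give
\begin{equation}\label{eq:piece}
\cK(\varphi\varphi_j)\lesssim\delta\int_{B_{2\sr}(y)}(|w|+\fd).
\end{equation}

Otherwise $w$ has constant sign on $B_{2\sr}(y)$, and $|w|\gtrsim b(p)^2$ there.
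Then $\cK(\varphi\varphi_j)=\pm\int_{t_1}^{t_2}\!\int(f-\tilde f)\varphi\varphi_j$.
We estimate the two forces separately by Lemma~\ref{lem:force}. This gives
\[
\cK(\varphi\varphi_j)\lesssim\delta\,\sr^{d+\alpha}b(p)^{2K+2}
\lesssim\delta\,\sr^{d+2}b(p)^2,
\]
and \eqref{eq:piece} holds again. Summing over $j$ and using the bounded overlap
completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove \eqref{eq:stab} for the smooth coefficients of
Section~\ref{sec:red}, with smooth data and $\eps,\tilde\eps>0$. Let $T'=T+1$ and
$L\ge2$. By Proposition~\ref{prop:model}, the models have strength
$\cM=C\cN L^{\alpha/4}\ge1$ on $[0,T']\times\{|x|\le L+2\}$. For constants
$K_1\ge1$ and $\delta_2=\delta_1\wedge K_1^{-1}$, define $r_0$ by
$\cM r_0^\alpha=\delta_2$, and put
\[
\ell(t)=\tfrac12\big(r_0^{-2}+t^{-1}+(T'-t)^{-1}\big)^{-1/2},\qquad
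V=\cM\ell^{\alpha-2}\ge1,\qquad\Omega(t)=K_1\int_0^tV .
\]
Since $\alpha>0$, the function $V$ is integrable on $(0,T')$, and
$\Omega(T')\lesssim_{K_1}\cM^{2/\alpha}$. This is why the initial data need no
regularity.

Let $\zeta$ be a spatial cutoff, with bounded derivatives, that equals one for
$|x|\le L$ and zero for $|x|\ge L+1$. Put
$\Theta=e^{-\Omega(t)-\jb x}$ and $\varphi=\zeta\Theta$. Since $K_1V\ell^2\le1$, the
function $\Theta$ varies on scale $\ell$, with constants independent of $K_1$. For
$0<t_1<t_2<T'$, take a Whitney partition of $[t_1,t_2]\times\supp\zeta$ with radius
$\ell/8$. Apply the rescaled Proposition~\ref{prop:kato} to each piece of
$\varphi$. The balls $B_{\ell(z_j)}(z_j)$ also have bounded overlap, so
\[
\cK(\varphi)\le C_0\int_0^{T'}\!\!\int V\Theta\,(|w|+\fd),
\]
with $C_0$ independent of $K_1$.

We have $\partial_t\varphi=-K_1V\varphi$, $a_*|\Delta\varphi|\le C_1V\Theta$ and
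$K_1\int Ve^{-\Omega}dt\le1$. Put $I(t)=\int_0^t\!\int V\Theta|w|$. Letting
$t_1\to0$ and using $|w|\le2R$ on $\{|x|\ge L\}$, we obtain
\[
e^{-\Omega(t_2)}\|w(t_2)\|_*+K_1I(t_2)\le\|w(0)\|_*+(C_0+C_1)I(T')+C\fd+Ce^{-L/2}.
\]
Choose $K_1=1+2(C_0+C_1)$. Letting $t_2\to T'$ bounds $I(T')$, and hence
\begin{equation}\label{eq:gron}
\sup_{t\le T}\|w(t)\|_*\le\exp\big(C\cN^{2/\alpha}L^{1/2}\big)
\big(\|w(0)\|_*+\fd+e^{-L/2}\big).
\end{equation}
The exponent is at most $\upsilon L/2+C_\upsilon\cN^{4/\alpha}$. Choosing $L$ with
$e^{-L/2}=e^{-1}\wedge(\|w(0)\|_*+\fd)$ gives \eqref{eq:stab}, with
$\log\mathfrak C\lesssim\cN^{4/\alpha}$. For periodic noise the factor $L^{1/2}$ is
absent from \eqref{eq:gron}, and we let $L\to\infty$ instead.

We now let $\eta\to0$. By locality, the functions $h_\beta$ for
$(A_\eta,\sigma_\eta)$ agree with those for $(A,\sigma)$ on $\{b>4\eta\}$. They
satisfy \eqref{eq:hbound} uniformly in $\eta$. So Lemma~\ref{lem:fixed} applies and
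gives (i). It also gives \eqref{eq:stab} for $\eps,\tilde\eps>0$ and all data
simultaneously, with $\cN$ replaced by its lower limit along a sequence
$\eta\to0$. By Fatou's lemma this variable satisfies the same moment bounds.

Take $v_0=\tilde v_0$ in \eqref{eq:stab}. The solution maps form a Cauchy family in
probability, uniformly in $v_0$ and $t\le T$. The estimate allows two different
mollifiers, so the limit does not depend on $\rho$. This is (ii). Passing to an
almost surely convergent subsequence and using Fatou's lemma once more extends
\eqref{eq:stab} to the cases $\eps=0$ and $\tilde\eps=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpz}]
Define $\Phi$, $A$ and $\sigma$ by
\[
\Phi'=\frac1a\exp\int_0^\cdot\frac{F_0}a,\qquad A'\circ\Phi=a,\qquad
\sigma\circ\Phi=\Phi'F_1 .
\]
Since $(a\Phi')'=\Phi'F_0$, the function $v^\eps=\Phi(u^\eps)$ solves
\eqref{eq:ren} if and only if $u^\eps$ solves the stated equation with
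$C_0^\eps=h^\eps(\Phi)/\Phi'$ and $C_1^\eps=(H^\eps)'(\Phi)$. For $\alpha_0>1/2$,
formula \eqref{eq:h2} and the identity
\[
(\sigma\sigma')(\Phi)/\Phi'=(aF_1'F_1-a'F_1^2+F_1^2F_0)/a
\]
give the counterterm of \cite{GH}.

Modify $A$ and $\sigma$ outside $\Phi([-R-1,R+1])$, so that $A$ is smooth and
uniformly elliptic on $\R$ and $\sigma$ has compact support. The counterterms do
not change on this interval. Apply Theorem~\ref{thm:main}, with $O$ a large
interval. If $F_1$ has compact support, we may enlarge $R$ so that
$\supp F_1\subset(-R,R)$ and keep $\sigma=0$ outside $\Phi([-R,R])$. The solution
then never leaves this interval, and the last claim follows.

In general, the solutions of the modified equation stay in a compact subset of
$O$. For small fixed $\eta$, the coefficients $A_\eta,\sigma_\eta$ agree there with
$A,\sigma$, up to an additive constant in $A$, and $b_\eta$ is bounded below. So
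the solutions are classical for $t>0$, and Section~\ref{sec:deg} applies to them.
Proposition~\ref{prop:holder} and Lemma~\ref{lem:good} give tight bounds in
$\cC^\alpha_{\rm loc}$ for $t>0$, uniformly in $v_0$. Interpolation with
Theorem~\ref{thm:main}(ii) gives convergence in every weaker H\"older norm. Recall
that $\alpha$ is arbitrarily close to $\alpha_0$, and that the counterterms do not
depend on this choice.

It remains to control the initial layer. Let $\bar v$ be the periodic solution of
$\partial_t\bar v=\Delta A(\bar v)$ with initial condition $v_0$. Let $g$ solve
$(\partial_t-\Delta)g=f$ with $g(0)=0$. Take $r_0$ as in the previous proof, and
$t\le r_0^2$. Proposition~\ref{prop:holder} and Lemma~\ref{lem:force} apply on
balls of radius comparable to $\sqrt t$. By the Schauder estimate, the part of $f$
in a dyadic time slab at height $t'\le t$ contributes $O(\cN t'^{\alpha/2})$ to
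$g$. Hence $\|g(t)\|_\infty\lesssim\cN t^{\alpha/2}$. Repeat the proof of
\eqref{eq:close} on $[0,t]\times\T^d$, with $\varrho\asymp\sqrt t$ and
$\ell=\epsilon\sqrt t$. For every small $\epsilon$ this gives
\begin{equation}\label{eq:layer}
\|v^\eps(t)-\bar v(t)\|_\infty\lesssim\epsilon^{\kappa_0}+\cN t^{\alpha/2}\epsilon^{-2}.
\end{equation}
So the left-hand side tends to zero in probability as $t\to0$, uniformly in $\eps$
and $v_0$, and the same holds for the limit $v$.

The function $\bar v$ takes values in $\Phi([-R,R])$. Let $\tau\le1$ be the first
time at which $v$ leaves $\Phi((-R-\frac12,R+\frac12))$ for some admissible $v_0$,
or $1$ if this does not happen earlier. Then $\tau>0$ almost surely. By
\eqref{eq:layer} and the uniform convergence at positive times, $v^\eps$ stays in
$\Phi([-R-1,R+1])$ up to time $\tau$ with probability tending to one. On this event
it solves the unmodified equation. If $u_0$ is continuous, then $\bar v$ is
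continuous up to $t=0$, and \eqref{eq:layer} gives convergence in
$\cC([0,\tau]\times\T^d)$.
\end{proof}

\end{document}
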